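\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\bbA}{\mathbb A}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbG}{\mathbb G}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\bj}{\mathbf j}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\card}{Card}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Integrals of rational functions]{The theorems of Roth and Schmidt for integrals of rational functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

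\begin{abstract}
We prove that every irrational number $\int_0^1 R(x)\,dx$, with $R\in\bbQ(x)$, has irrationality exponent $2$, and that linear forms in $1$ and such integrals satisfy Schmidt's lower bound. The same holds for real algebraic multiples of $\pi$. These results follow from a lower bound, with best possible exponent, for a class of linear forms in logarithms with algebraic coefficients of any degree. The constants are not effective.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Given $N$ real numbers which are linearly independent over $\bbQ$, the box principle produces infinitely many integer combinations of them of size $O(H^{1-N})$, where $H$ is the largest absolute value of the coefficients. Roth \cite{Ro} and Schmidt \cite{Sc} showed that this exponent cannot be improved for algebraic numbers. The same is expected of the \emph{Baker periods}
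\[
\beta_0+\beta_1\log a_1+\cdots+\beta_t\log a_t,\qquad a_j,\beta_j \text{ algebraic}.
\]
In particular, an irrational real Baker period $\xi$ should have $\mu(\xi)=2$, where $\mu(\xi)$ is the supremum of the $\nu$ for which $|\xi-p/q|<q^{-\nu}$ has infinitely many solutions. Baker's theory \cite{Ba} gives effective exponents, but they are large and grow with the heights and the degrees.

In September 2026, OpenAI \cite{OAI} proved that $\mu(\pi)=2$. That proof uses an interpolation determinant, in the sense of Laurent \cite{La}, with many variables of widely separated weights. Liu, Jiang and Zhang \cite{LJZ} and Chudnovsky \cite{C1} then treated the logarithm of a rational number, and Chudnovsky \cite{C2} found the best possible exponent for linear forms in $1$ and logarithms of rational numbers.

Irrational algebraic data are harder, since the determinant is then usually small at only one embedding of a number field. For $a>0$ of degree $d$, this leads to $\mu(\log a)\leq 2d$ in \cite{C1}. There the exponent $2$ is also obtained for some quadratic normalisations, such as $\log a/\sqrt{D}$. By adding interpolation points, Chudnovsky \cite{C3} reached $\mu(\log a)\leq r(a)+2\leq d+1$, where $r(a)$ is the rank of the group generated by the ratios of conjugates of $a$. G.~V. and D.~V. Chudnovsky \cite{CC} extended this to linear forms with rational integer coefficients and no constant term.

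The integral of a rational function over $\bbQ$ is a Baker period in which both the $a_j$ and the $\beta_j$ can have any degree. As far as we know, the results above do not give the exponent of $\int_0^1 dx/(x^3+x+1)$, or of $\sqrt[3]{2}\,\pi$. We settle the problem for all such numbers. Our main result, Theorem~\ref{thm:main}, has the following consequences.

\begin{itemize}
\item Every irrational number $\int_0^1R(x)\,dx$, with $R\in\bbQ(x)$, has exponent $2$. So does $\beta\pi$, for every real algebraic $\beta\neq0$. Linear forms in $1$ and these numbers satisfy Schmidt's bound (Theorem~\ref{thm:eg1}).
\item Arbitrary real linear forms in logarithms, defined over a real number field $K$, satisfy Schmidt's bound when the constant term runs through the integers of $K$ (Corollary~\ref{cor:field}).
\item An irrational real Baker period with $a_1,\ldots,a_t\in\bbQ$ has exponent at most $t+3$, whatever the degrees of the $\beta_j$ (Theorem~\ref{thm:eg2}).
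\end{itemize}

\subsection{Steps of the proof}

There are four steps.

\noindent
(1) Assuming that the result fails, we choose $m$ very small values of the linear form, with heights of very different sizes.

\noindent
(2) We attach to each Baker period a torus of dimension $[E:\bbQ]$, where $E$ is a Galois field containing all the data. The slopes of our derivations form a basis of $E$, and our points are indexed by the integers of $E$. The conjugates of the points then lie close to a few parallel analytic subvarieties, at \emph{every} embedding of $E$.

\noindent
(3) Comparing an upper and a lower bound, we show that the rows of the resulting interpolation matrix are linearly dependent.

\noindent
(4) An interpolation lemma shows that they are independent.

Step~(2) is the new ingredient. It multiplies the dimension of the torus and the rank of the group of points by the same factor $[E:\bbQ]$, which therefore cancels. A related use of a basis of a number field occurs in the work of Bertrand and Masser \cite{BM}. The plan of steps (1), (3) and (4) is that of \cite{OAI}, which was carried over to tori of higher dimension, with rational slopes, in \cite{C1,C2}. Sorting a box of points into classes at each embedding is the idea of \cite{C3}. As our slopes are irrational, we give all the proofs.

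\subsection{Future work}

We do not prove that all irrational real Baker periods have exponent $2$. For $\pi+\sqrt2$, our bound is $3$. For $\log\left((1+\sqrt5)/2\right)$, it is the bound $3$ of \cite{C3}. Nor do we improve the bound $\mu(\log3/\log2)\leq3$ of \cite{C1}. As in Roth's theorem, it remains open to make the constants effective.

\subsection{Structure of this article}

Section~\ref{sect:result} contains our conventions and the main theorem. The lemmas are in Section~\ref{sect:prelims} and the proof is completed in Section~\ref{sect:proof}. Section~\ref{sect:how} applies the theorem to arbitrary Baker periods, and Section~\ref{sect:eg} treats the examples above.

\section{Results}
\label{sect:result}

\subsection{Conventions}

Let $\Qbar$ be the field of algebraic numbers in $\bbC$. A \emph{symmetric form} is a finite sum
\[
\lambda=\sum_{j\in J}\gamma_j\log a_j,\qquad \gamma_j\in\Qbar,\quad a_j\in\Qbar^{\times},
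\]
such that every automorphism of $\Qbar$ permutes the family of pairs $(\gamma_j,a_j)_{j\in J}$. Each $\log a_j$ is an arbitrary determination of the logarithm, chosen separately for each index $j$. The symmetric forms make up a $\bbQ$-vector space $\cS\subset\bbC$.

Clearly $\log a\in\cS$ for $a\in\bbQ^\times$. We also have
\begin{equation}
\label{eq:pi}
\Qbar\pi\subset\cS .
\end{equation}
Indeed, to obtain $\beta\pi$, let the $\gamma_j$ be the conjugates of $\gamma_1=\beta/(2\sqrt{-1})$, let all the $a_j$ be $1$, and take $\log a_1=2\pi\sqrt{-1}$ and $\log a_j=0$ for $j\neq1$.

Let $s\geq1$ and $n\geq0$. We consider algebraic numbers $\alpha_1,\ldots,\alpha_s$, numbers
\begin{equation}
\label{eq:xi}
\xi_k=\sum_{h=1}^{s}\alpha_h\lambda_{hk},\qquad
\lambda_{hk}=\sum_{j\in J_{hk}}\gamma_j\log a_j\in\cS\qquad(1\leq k\leq n),
\end{equation}
where the index sets $J_{hk}$ are disjoint, and the linear form
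\[
\Lambda(p,q)=p\cdot\alpha+q\cdot\xi,\qquad (p,q)\in\bbQ^s\times\bbQ^n .
\]

\subsection{Notation}

We use the following notation throughout.

$\bullet$ $\bbN$ is the set of non-negative integers, $\|\cdot\|$ is the maximum norm and $|\tau|$ is the sum of the entries of a multi-index $\tau$. Functions such as $e^z$ and $\log(1+t)$ are applied to vectors coordinate by coordinate.

$\bullet$ $E\subset\bbC$ is a Galois number field containing all the $\alpha_h$, $\gamma_j$ and $a_j$. Its degree is $D$, its Galois group is $G$ and its ring of integers is $\cO$.

$\bullet$ $\omega_1,\ldots,\omega_D$ is a $\bbZ$-basis of $\cO$. We write $\gamma=\sum_l[\gamma]_l\,\omega_l$, with $[\gamma]_l\in\bbZ$, for $\gamma\in\cO$.

$\bullet$ $r=nD$, and the coordinates of $\bbC^r$ are indexed by the pairs $(k,l)$ with $1\leq k\leq n$ and $1\leq l\leq D$. For $q=(q_k)\in\bbQ^n$ and $\sigma\in G$, we put
\[
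\ell_q^{\sigma}(z)=\sum_{k=1}^{n}\sum_{l=1}^{D}q_k\,\sigma(\omega_l)\,z_{kl}.
\]
We omit $\sigma$ when it is the identity.

\subsection{Main Theorem}

\begin{thm}
\label{thm:main}
Let $\alpha_1,\ldots,\alpha_s$ be algebraic numbers and let $\xi_1,\ldots,\xi_n$ be as in \eqref{eq:xi}. Suppose that these $s+n$ numbers are linearly independent over $\bbQ$. For every $\varepsilon>0$, there is $c>0$ such that
\[
\left|\Lambda(p,q)\right|\geq c\,\|(p,q)\|^{1-s-n-\varepsilon}
\]
for all non-zero $(p,q)\in\bbZ^s\times\bbZ^n$.
\end{thm}

When the $s+n$ numbers are real, the box principle shows that $1-s-n$ cannot be replaced by a larger number.

\section{Preliminaries}
\label{sect:prelims}

\subsection{Schmidt's theorem}

We need the case $n=0$, which is due to Schmidt \cite{Sc}.

\begin{thm}[Schmidt]
\label{thm:Sch}
Let $\alpha_1,\ldots,\alpha_s$ be algebraic numbers which are linearly independent over $\bbQ$. For every $\varepsilon>0$, there is $c>0$ with $|p\cdot\alpha|\geq c\|p\|^{1-s-\varepsilon}$ for all non-zero $p\in\bbZ^s$.
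\end{thm}

This is usually stated for real numbers. The complex case follows by applying it to the numbers $\operatorname{Re}\alpha_h+\gamma\operatorname{Im}\alpha_h$, where $\gamma$ is a real algebraic number outside the field generated by these real and imaginary parts.

\subsection{Degeneracies}
\label{subsect:degen}

Until the end of Section~\ref{sect:proof}, we suppose that Theorem~\ref{thm:main} is false, and we fix a counterexample with $n$ minimal. By Theorem~\ref{thm:Sch}, $n\geq1$. There is a real number $\nu>s+n$ such that
\begin{equation}
\label{eq:sol}
|\Lambda(p,q)|\leq\|(p,q)\|^{1-\nu}
\end{equation}
holds for infinitely many non-zero integer vectors $(p,q)$, which we call \emph{solutions}. Let $U$ be a subspace of $\bbQ^{s+n}$ of least dimension among those containing infinitely many solutions. So each proper subspace of $U$ contains only finitely many.

\begin{lem}
\label{lem:degen}
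{\rm (a)} The map $U\to\bbQ^n$, $(p,q)\mapsto q$, is surjective.

\noindent
{\rm (b)} If $p=0$ for all $(p,q)\in U$, then some $\xi_k$ is not in $\Qbar\pi$.
\end{lem}

\begin{proof}
(a) Otherwise, the image lies in a hyperplane. Let $e_1,\ldots,e_{n-1}$ be a basis of its group of integer points. The numbers $e_k\cdot\xi$ have the form \eqref{eq:xi} and, together with the $\alpha_h$, are linearly independent. By the minimality of $n$, the theorem applies to them. With $\varepsilon=1$, it gives $|\Lambda(p,q)|\gg\|(p,q)\|^{1-s-n}$ for the solutions in $U$. This contradicts \eqref{eq:sol}.

(b) Otherwise, Theorem~\ref{thm:Sch} for the numbers $\xi_k/\pi$ gives $|\Lambda(0,q)|\gg\|q\|^{-n}$, which again contradicts \eqref{eq:sol}.
\end{proof}

\subsection{The interpolation points}

Fix a positive integer $f$ such that all the $f\alpha_h$ and $f\gamma_j$ lie in $\cO$, and put $\cM=(f\cO)^s$. We define a homomorphism $Y:\cM\to(E^\times)^r$ by
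\[
Y_{kl}(x)=\prod_{h=1}^{s}\ \prod_{j\in J_{hk}}a_j^{[x_h\gamma_j]_l}.
\]
For $\sigma\in G$, we say that $x\in\cM$ is \emph{$\sigma$-good} if there are $z\in\bbC^r$ and $y\in\bbC$ with
\begin{equation}
\label{eq:good}
e^z=\sigma Y(x)\quad\text{and}\quad
\ell_q^\sigma(z)+\sigma(p\cdot x)=y\,\Lambda(p,q)\ \text{ for all }(p,q)\in U .
\end{equation}
The triples $(x,z,y)$ satisfying \eqref{eq:good} form an additive group.

\begin{lem}
\label{lem:points}
There is a subgroup $\cM'$ of $\cM$, of rank $g\leq sD$, with the following properties.

\noindent
{\rm (a)} If $x\in\cM'$, $x\neq0$ and $Y(x)=1$, then $p\cdot x$ does not vanish identically on $U$.

\noindent
{\rm (b)} For each $\sigma\in G$, there is a subgroup $\Gamma_\sigma$ of $\cM'$, of rank $D$, whose elements are $\sigma$-good.
\end{lem}

\begin{proof}
Let $\cM_0$ be the group of all $x\in\cM$ such that $Y(x)=1$ and $p\cdot x=0$ on $U$. Choose $\cM'$ so that $\cM'\cap\cM_0=\{0\}$ and $\cM'+\cM_0$ has finite index, $f'$, in $\cM$. Then (a) holds.

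Fix $\sigma$. Since the $\lambda_{hk}$ are symmetric, there is a permutation $j\mapsto j'$ of each $J_{hk}$ with $\sigma(\gamma_j)=\gamma_{j'}$ and $\sigma(a_j)=a_{j'}$. For $y\in f^2\cO$, put
\[
x_h=\sigma^{-1}(y\alpha_h),\qquad
z_{kl}=\sum_{h=1}^{s}\sum_{j\in J_{hk}}[x_h\gamma_j]_l\,\log a_{j'} .
\]
Then $x\in\cM$ and $e^z=\sigma Y(x)$. As $\sum_l[\gamma]_l\,\sigma(\omega_l)=\sigma(\gamma)$ for $\gamma\in\cO$, we have
\begin{equation}
\label{eq:key}
\sum_{l=1}^{D}\sigma(\omega_l)z_{kl}
=\sum_{h=1}^{s}\sigma(x_h)\sum_{j\in J_{hk}}\gamma_{j'}\log a_{j'}
=y\,\xi_k .
\end{equation}
Also $\sigma(p\cdot x)=y\,p\cdot\alpha$. So \eqref{eq:good} holds. As $y$ varies, these $x$ form a group $\Gamma$ of rank $D$.

We claim that $\Gamma\cap\cM_0=\{0\}$. Suppose that $y\neq0$ and $x\in\cM_0$. Then $p\cdot\alpha=0$, and hence $p=0$, on $U$. Moreover, $e^z=1$, so \eqref{eq:key} shows that every $\xi_k$ lies in $\Qbar\pi$. This contradicts Lemma~\ref{lem:degen}(b).

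The elements of $\cM_0$ are $\sigma$-good, with $z=0$ and $y=0$. So we can take for $\Gamma_\sigma$ the image of $f'\Gamma$ under the projection $\cM'\oplus\cM_0\to\cM'$.
\end{proof}

\subsection{The determinant}
\label{subsect:det}

Fix real numbers $\nu_1$ and $\nu_2$ with $s+n<\nu_1<\nu_2<\nu$. For $0<\theta<1$, put $\theta'=\theta^{1-1/\nu_2}$. Since $(1-\theta)/(\theta'-\theta)\to\nu_2$ as $\theta\to1$, we can fix a rational $\theta$ such that
\begin{equation}
\label{eq:gap}
c_0:=\nu(\theta'-\theta)-(1-\theta)>0 .
\end{equation}
We also fix bases of $\cM'$ and of each $\Gamma_\sigma$. The letter $C$ denotes positive constants, not always the same, which depend only on the choices made so far.

Let $m$ be a positive integer and put
\[
Q=\left\lceil\theta^{-m/(\nu_1D)}\right\rceil,\qquad v_0=m,\qquad w_0=mQ .
\]
Since $g+r\leq(s+n)D$, we have
\begin{equation}
\label{eq:Q}
Q^{g+r}\theta^m\leq C\theta^{m(1-(s+n)/\nu_1)}\quad\text{and}\quad
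Q^{-D}(\theta'/\theta)^m\leq\theta^{m(1/\nu_1-1/\nu_2)} .
\end{equation}
Both bounds tend to $0$ exponentially as $m\to\infty$.

Let $\Sigma$ be the set of the $Q^g$ elements of $\cM'$ with all coordinates in $\{0,\ldots,Q-1\}$. Let $(p^{(i)},q^{(i)})$, $1\leq i\leq m$, be solutions in $U$, and put
\[
w_i=\left\lceil\log\|(p^{(i)},q^{(i)})\|\right\rceil,\qquad v_i=w_i/\theta,\qquad
\ell_i=\ell_{q^{(i)}},\qquad c_i(x)=-p^{(i)}\cdot x .
\]
We assume that all $w_i\geq w_0$, and we write $w=(w_1,\ldots,w_m)$ and $v=(v_1,\ldots,v_m)$.

We use variables $Y$ and $t$ with $r$ coordinates each, and $X$ and $u$ with $m$ coordinates each. The \emph{weight} of $Y^\kappa X^\varphi$ is $w_0|\kappa|+w\cdot\varphi$, and the \emph{order} of $t^\tau u^\rho$ is $v_0|\tau|+v\cdot\rho$.

For a positive integer $N$, we form the following matrix. Its columns are indexed by the monomials $P=Y^\kappa X^\varphi$ of weight at most $N$. Its rows are indexed by the triples $(x,\tau,\rho)$, where $x\in\Sigma$ and $t^\tau u^\rho$ has order less than $N$. The entry is the coefficient of $t^\tau u^\rho$ in
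\begin{equation}
\label{eq:entry}
P\Bigl(Y(x)(1+t),\ \bigl(c_i(x)+u_i+\ell_i(\log(1+t))\bigr)_{1\leq i\leq m}\Bigr).
\end{equation}
Let $M$ be the number of rows and let $\Delta\in E$ be any $M\times M$ minor. For all rows and columns,
\begin{equation}
\label{eq:sizes}
|\kappa|\leq\frac{N}{mQ},\qquad|\varphi|\leq\frac{N}{mQ},\qquad|\tau|\leq\frac Nm,\qquad w\cdot\rho\leq\theta N .
\end{equation}
Below, ``$N$ large'' means large in terms of everything else, including $m$ and the chosen solutions.

\subsection{Some combinatorial inequalities}

For positive $e_1,\ldots,e_d$, the number of $\tau\in\bbN^d$ with $e\cdot\tau\leq N$ is at least $N^d/(d!\,e_1\cdots e_d)$, and is asymptotic to this as $N\to\infty$.

Fix $\sigma\in G$. A \emph{class} is a coset of $\Gamma_\sigma$ which meets $\Sigma$. A \emph{label} is a triple made up of a class, some $\delta\in\bbN^m$ and some $\bj\in\bbN^r$. It is \emph{low} if $w\cdot\delta\leq\theta'N$ and $|\bj|\leq3\nu N$.

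\begin{lem}
\label{lem:count}
If $m\geq C$ and $N$ is large, then there are at most $M/m$ low labels.
\end{lem}

\begin{proof}
Pick an element of $\Sigma$ in each class, and add to it the $Q^D$ elements of $\Gamma_\sigma$ with coordinates in $\{0,\ldots,Q-1\}$. The sums are distinct, and their coordinates in $\cM'$ are at most $CQ$ in absolute value. So there are at most $CQ^{g-D}$ classes. For large $N$, the number of low labels is therefore at most
\[
CQ^{g-D}\frac{(\theta'N)^m}{m!\,w_1\cdots w_m}N^r,
\qquad\text{while}\qquad
M\sim\frac{Q^g\theta^mN^{m+r}}{(m+r)!\,m^r\,w_1\cdots w_m}.
\]
The ratio is at most $Cm^{2r}Q^{-D}(\theta'/\theta)^m$, and we conclude by \eqref{eq:Q}.
\end{proof}

\subsection{An upper bound for $|\sigma\Delta|$}

\begin{prop}
\label{prop:upper}
If $m\geq C$ and $N$ is large, then for every $\sigma\in G$,
\[
\log|\sigma\Delta|\leq\left(-c_0+C/m\right)MN .
\]
\end{prop}

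\begin{proof}
Put $\widetilde\ell_i=e^{-w_i}\ell^\sigma_{q^{(i)}}$ and $\widetilde c_i(x)=e^{-w_i}\sigma c_i(x)$. The coefficients of $\widetilde\ell_i$ are at most $C$ in absolute value, and $|\widetilde c_i(x)|\leq CQ$ on $\Sigma$. Let $\widetilde\Delta$ be defined like $\Delta$, but using $\sigma Y(x)$, $\widetilde c_i(x)$ and $\widetilde\ell_i$. Each entry of $\sigma\Delta$ is $e^{w\cdot(\varphi-\rho)}$ times the corresponding entry of $\widetilde\Delta$. So
\begin{equation}
\label{eq:scale}
\log|\sigma\Delta|\leq MN-\sum_{\text{rows}}w\cdot\rho+\log|\widetilde\Delta| .
\end{equation}

We first locate the points. In each class, pick $x_0\in\Sigma$ and $z_0\in\bbC^r$ with $e^{z_0}=\sigma Y(x_0)$ and $\|z_0\|\leq CQ$. Put $b_i=\widetilde c_i(x_0)-\widetilde\ell_i(z_0)$. The vector $b$ depends only on the class, and $\|b\|\leq CQ$.

If $x\in\Sigma$ is in the class of $x_0$, then the coordinates of $x-x_0$ in the basis of $\Gamma_\sigma$ are at most $CQ$ in absolute value. So some triple $(x-x_0,z,y)$ satisfies \eqref{eq:good} with $\|z\|,|y|\leq CQ$. Putting $z(x)=z_0+z$, we obtain
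\[
e^{z(x)}=\sigma Y(x),\qquad
\widetilde c_i(x)=\widetilde\ell_i(z(x))+b_i+\eta_i(x),
\]
where $\eta_i(x)=-e^{-w_i}y\,\Lambda(p^{(i)},q^{(i)})$. By \eqref{eq:sol},
\begin{equation}
\label{eq:eta}
|\eta_i(x)|\leq CQe^{-\nu w_i}.
\end{equation}

Next we expand the rows. Choose $R\leq CQ$ with $\|z(x)\|+1\leq R/2$ for all $x\in\Sigma$. For each class and each column $P$, write
\[
P\bigl(e^z,\ \widetilde\ell(z)+b+u\bigr)=\sum_{\delta,\bj}F_P(b,\delta,\bj)\,u^\delta(z/R)^{\bj}.
\]
Only $\delta$ with $w\cdot\delta\leq N$ occur. Cauchy's inequality for $\|z\|\leq R$ and $\|u\|\leq1$, along with \eqref{eq:sizes}, gives
\[
|F_P(b,\delta,\bj)|\leq e^{R|\kappa|}(CQ)^{|\varphi|}\leq e^{CN/m}.
\]
Now replace $z$ by $z(x)+\log(1+t)$ and $u$ by $u+\eta(x)$. We see that the row $(x,\tau,\rho)$ of $\widetilde\Delta$ is the sum, over $\delta\geq\rho$ with $w\cdot\delta\leq N$ and over all $\bj$, of the vectors $\left(F_P(b,\delta,\bj)\right)_P$ multiplied by the scalars
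\[
\binom{\delta}{\rho}\eta(x)^{\delta-\rho}\cdot
\left(\text{coefficient of $t^\tau$ in }\left(\frac{z(x)+\log(1+t)}{R}\right)^{\bj}\right).
\]
By Cauchy's inequality for $\|t\|\leq1/2$, the last factor is at most $2^{|\tau|-|\bj|}$ in absolute value. Using \eqref{eq:sizes}, \eqref{eq:eta} and $|\delta|\leq N/(mQ)$, the scalar is at most
\begin{equation}
\label{eq:scalar}
e^{CN/m}\,e^{\nu w\cdot\rho}\cdot\left(e^{-\nu w\cdot\delta}\,2^{-|\bj|/2}\right)\cdot2^{-|\bj|/2}
\end{equation}
in absolute value.

By multilinearity, $\widetilde\Delta$ is an absolutely convergent sum over all ways of choosing $(\delta,\bj)$, and hence a label, for each row. Each term is a product of $M$ scalars and of a determinant of absolute value at most $M!\,e^{CMN/m}$. This determinant vanishes unless the $M$ labels are distinct. In that case, at most $M/m$ of them are low, by Lemma~\ref{lem:count}.

The bracket in \eqref{eq:scalar} is always at most $1$. For a label which is not low, it is at most $e^{-\nu\theta'N}$, since $2^{3/2}>e$. So the product of the $M$ brackets is at most $e^{-\nu\theta'(1-1/m)MN}$. The sum of $2^{-|\bj|/2}$ over the pairs $(\delta,\bj)$ available to one row is $O(N^m)$, and $M=O(N^{m+r})$. So these sums and the factor $M!$ contribute $O(M\log N)$ to the logarithm. Therefore, for large $N$,
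\[
\log|\widetilde\Delta|\leq\nu\sum_{\text{rows}}w\cdot\rho-\nu\theta'MN+CMN/m .
\]
We insert this in \eqref{eq:scale} and use $w\cdot\rho\leq\theta N$. As $1+(\nu-1)\theta-\nu\theta'=-c_0$, the result follows.
\end{proof}

\subsection{A lower bound for the norm of $\Delta$}

\begin{prop}
\label{prop:lower}
If $\Delta\neq0$, then $\sum_{\sigma\in G}\log|\sigma\Delta|\geq-CMN/m$.
\end{prop}

\begin{proof}
As in \cite{OAI}, we truncate the logarithms. Let $L_i(t)$ be the Taylor polynomial of $\log(1+t)$ of degree $\lfloor v_i/v_0\rfloor$. In the substitution
\[
u_i\mapsto u_i+\ell_i\bigl(L_i(t)-\log(1+t)\bigr)\qquad(1\leq i\leq m),
\]
all the terms added to $u_i$ have order greater than $v_i$. So it acts on $E[[t,u]]$ modulo the terms of order at least $N$. It sends each monomial to itself plus terms of lower degree in $u$, so its determinant is $1$. Hence $\Delta$ is unchanged when $\ell_i(\log(1+t))$ is replaced by $\ell_i(L_i(t))$ in \eqref{eq:entry}.

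The coefficients of $L_i$ have a common denominator $d_i\leq3^{v_i/v_0}$, by \cite{Ha}. There is a positive integer $d_0\leq C$ with $d_0^{Q}Y(x)\in\cO^r$ for all $x\in\Sigma$. The $c_i(x)$ and the coefficients of $\ell_i$ lie in $\cO$. So, after the replacement, the column $Y^\kappa X^\varphi$ becomes integral on multiplying it by
\[
d_0^{Q|\kappa|}\prod_{i=1}^m d_i^{\varphi_i}\leq d_0^{N/m}\,3^{N/(\theta m)}\leq e^{CN/m}.
\]
Since the norm of a non-zero element of $\cO$ is at least $1$ in absolute value, the result follows.
\end{proof}

\subsection{Synthesis}

\begin{prop}
\label{prop:synth}
If $m\geq C$ and $N$ is large, then the rows of the matrix in Subsection~\ref{subsect:det} are linearly dependent.
\end{prop}

\begin{proof}
Otherwise, some $\Delta$ is non-zero. Propositions~\ref{prop:upper} and \ref{prop:lower} then give $c_0\leq C/m$, which is false for large $m$, by \eqref{eq:gap}.
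\end{proof}

\subsection{An interpolation lemma}

Put $d=r+m$ and $K=4d^4$.

\begin{prop}
\label{prop:interp}
Suppose that $m\geq n$ and that the following conditions hold.

\noindent
{\rm (i)} $Q^{g+r}\theta^m\leq1/2$, \ $\left(1+1/(4d)\right)\theta\leq1$ \ and \ $\theta^nQ>K^{n+r}$.

\noindent
{\rm (ii)} $w_i>\theta^{-m}K^dw_{i-1}$ for $1\leq i\leq m$.

\noindent
{\rm (iii)} Any $n$ of the vectors $q^{(1)},\ldots,q^{(m)}$ are linearly independent.

\noindent
{\rm (iv)} If $x,x'\in\Sigma$ are distinct and $Y(x)=Y(x')$, then $c_i(x)\neq c_i(x')$ for all $i$.

Then there are arbitrarily large $N$ for which the rows of the matrix in Subsection~\ref{subsect:det} are linearly independent.
\end{prop}

We work over $\bbC$. Put $\bbG=(\bbC^\times)^r\times\bbC^m$, which is open in $\bbA^d$. The points $(Y(x),c(x))\in\bbG$, for $x\in\Sigma$, are distinct by (iv). We call them the \emph{centres}. At each centre, the substitution in \eqref{eq:entry} defines local coordinates $(t,u)$.

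We write $T_a$ for any one of the $d$ coordinates $Y_{kl}$ and $X_i$, and speak of torus indices $a=(k,l)$ and additive indices $a=i$. Put $(W_a,V_a)=(w_0,v_0)$ in the first case and $(W_a,V_a)=(w_i,v_i)$ in the second. We use the commuting derivations
\[
\cD_{kl}=Y_{kl}\frac{\partial}{\partial Y_{kl}}+\sum_{i=1}^mq^{(i)}_k\omega_l\frac{\partial}{\partial X_i},
\qquad\cD_i=\frac{\partial}{\partial X_i},
\]
and the dual differential forms
\[
\psi_{kl}=dY_{kl}/Y_{kl},\qquad\psi_i=dX_i-\ell_i(dY/Y).
\]
The $\cD_a$ do not increase the weight of a polynomial. At a centre, they become $(1+t_{kl})\,\partial/\partial t_{kl}$ and $\partial/\partial u_i$, so $\cD_a$ lowers the order by at most $V_a$.

The first lemma is a multiplicity estimate of the kind found in \cite{Ph} and \cite{Fa}.

\begin{lem}
\label{lem:mult}
Let $\cF$ be a finite set of polynomials of weight at most $N$. Let $Z$ be an irreducible component, of codimension $c\geq1$, of their set of common zeros in $\bbG$. Suppose that $\cD^\tau F$ vanishes on $Z$ whenever $F\in\cF$ and $V\cdot\tau\leq N/(4d^2)$. Let $A$ and $B$ be sets of $c$ indices such that $(dT_a)_{a\notin A}$ and $(\psi_a)_{a\notin B}$ are both bases of $\Omega=\Omega_{\bbC(Z)/\bbC}$. Then
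\[
\prod_{a\in A}W_a\leq K^c\prod_{a\in B}V_a .
\]
\end{lem}

\begin{proof}
Let $\cO_Z$ be the local ring of $\bbG$ along $Z$ and let $\fm$ be its maximal ideal. Let $L$ be the length of $\cO_Z/(\cF)$, which is finite.

The $T_a$ with $a\notin A$ form a transcendence basis of $\bbC(Z)$. Over the field that they generate, $Z$ becomes a closed point of the affine space with coordinates $(T_a)_{a\in A}$. It is an isolated zero of $c$ general linear combinations of the elements of $\cF$. These have degree at most $N/W_a$ in $T_a$. B\'ezout's inequality for isolated zeros in a product of projective lines \cite[Chapter~12]{Fu} gives
\[
L\leq c!\prod_{a\in A}(N/W_a).
\]

By the hypothesis on $B$, the map $\fm/\fm^2\to\bbC(Z)^B$, $F\mapsto(\cD_aF)_{a\in B}$, is an isomorphism. So there are $g_a\in\fm$, for $a\in B$, such that the matrix $(\cD_ag_{a'})_{a,a'\in B}$ is the identity modulo $\fm$. List the $\tau\in\bbN^B$ with $V\cdot\tau\leq N/(4d^2)$ as $\tau_1,\ldots,\tau_e$, so that $|\tau_j|$ is non-decreasing. For $0\leq j\leq e$, let $I_j$ be the set of $F\in\cO_Z$ with $\cD^{\tau_1}F,\ldots,\cD^{\tau_j}F\in\fm$. By Leibniz's rule, $I_j$ is an ideal. It contains $\cF$, and $g^{\tau_j}\in I_{j-1}\setminus I_j$ for $j\geq1$. Hence
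\[
L\geq e\geq\frac1{c!}\prod_{a\in B}\frac{N}{4d^2V_a}.
\]
Since $(c!)^2(4d^2)^c\leq K^c$, the lemma follows.
\end{proof}

For an irreducible curve $\mathcal C\subset\bbA^d$, we put
\[
\deg_W\mathcal C=\sum_{\mathfrak p}\max\left\{0,\ \max_a\frac{-\ord_{\mathfrak p}T_a}{W_a}\right\},
\]
where $\mathfrak p$ runs through the points of a smooth projective model of $\mathcal C$. We also put
\[
h(\mathcal C)=\sum_{\mathfrak p}\min\left\{\min_{k,l}\frac{\ord_{\mathfrak p}t_{kl}}{v_0},\ \min_i\frac{\ord_{\mathfrak p}u_i}{v_i}\right\},
\]
where now $\mathfrak p$ runs through those points which lie over a centre.

\begin{lem}
\label{lem:curve}
Under the hypotheses of Proposition~\ref{prop:interp}, every irreducible curve $\mathcal C\subset\bbA^d$ satisfies
\[
\deg_W\mathcal C\geq\left(1+\frac1{4d}\right)h(\mathcal C).
\]
\end{lem}

\begin{proof}
Suppose not. Then $\mathcal C$ passes through a centre. We ask that a polynomial of weight at most $N$ have order at least $(1+1/(2d))N$ at each centre. As $N\to\infty$, the ratio of the number of conditions to the number of coefficients tends to $Q^{g+r}\theta^m(1+1/(2d))^d$, which is less than $1$ by (i). So, for some $N$, there is such a polynomial $F\neq0$.

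Let $V\cdot\tau\leq N/(4d)$. If $\cD^\tau F$ were not zero on $\mathcal C$, it would have at least $(1+1/(4d))Nh(\mathcal C)$ zeros and at most $N\deg_W\mathcal C$ poles there. So it vanishes on $\mathcal C$.

For $0\leq j\leq d$, let $Z_j\subset\bbG$ be the set of common zeros of the $\cD^\tau F$ with $V\cdot\tau\leq jN/(4d^2)$. The largest dimension of a component of $Z_j$ containing $\mathcal C\cap\bbG$ is non-increasing in $j$, and lies between $1$ and $d-1$. So some $Z_j$ and $Z_{j+1}$ have a common component $Z$ containing $\mathcal C\cap\bbG$. Lemma~\ref{lem:mult} applies to $Z$, with $\cF$ the set of polynomials defining $Z_j$.

Let $\Omega_0\subset\Omega$ be the span of the $\psi_{kl}$, and let $J$ be a set of torus indices giving a basis of $\Omega_0$. Let $I$ be the set of those $i$ for which $dX_i$ is not in the span of $\Omega_0$ and $dX_1,\ldots,dX_{i-1}$. Since $\psi_i\equiv dX_i$ modulo $\Omega_0$, both $(dT_a)_{a\in I\cup J}$ and $(\psi_a)_{a\in I\cup J}$ are bases of $\Omega$. Let $A$ be the complement of $I\cup J$.

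\emph{We claim that $\psi_i=0$ in $\Omega$ for each additive index $i\notin I$.} The form $\psi_i$ is a combination of the $\psi_a$ with $a\in J$, or with $a\in I$ and $a<i$. If it is not zero, we can exchange it for one of these $\psi_a$ and obtain another basis. So Lemma~\ref{lem:mult} applies with $B=(A\setminus\{i\})\cup\{a\}$. As $v_0\leq w_0$, we have $\prod_{A}V_{a'}\leq\theta^{-m}\prod_{A}W_{a'}$, and the lemma gives $v_i/V_a\leq\theta^{-m}K^d$. But $v_i/V_a\geq w_i/w_{i-1}$. This contradicts (ii) and proves the claim.

Thus $dX_i=\ell_i(dY/Y)$ on $Z$ for $i\notin I$. We take residues along any prime divisor of a normal projective model of $Z$. This gives
\[
\sum_{l=1}^D\omega_l\,\ord\left(\prod_{k=1}^nY_{kl}^{q_k^{(i)}}\right)=0 .
\]
The $\omega_l$ are linearly independent over $\bbQ$, so each of these $D$ products has neither zeros nor poles. Therefore they are constant on $Z$, and so is $X_i$. There are now two cases.

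$\bullet$ Fewer than $n$ additive indices lie outside $I$. Then $\card A<n+r$. Also, $A$ contains a torus index. This is because $A$ is not empty, and an additive index in $A$ gives a non-trivial relation among the $\psi_{kl}$, as $q^{(i)}\neq0$. Lemma~\ref{lem:mult}, with $B=A$, gives $\theta^nQ\leq K^{n+r}$. This contradicts (i).

$\bullet$ At least $n$ additive indices lie outside $I$. By (iii), all the $Y_{kl}$ are constant on $Z$, and hence on $\mathcal C$. So is some $X_i$. By (iv), $\mathcal C$ contains only one centre, say that of $x$. Choose $i'$ such that $X_{i'}$ is not constant on $\mathcal C$, and let $e$ be its degree as a function on $\mathcal C$. On $\mathcal C$, we have $t=0$ and $u_{i'}=X_{i'}-c_{i'}(x)$. Hence
\[
h(\mathcal C)\leq e/v_{i'}=\theta e/w_{i'}\leq\theta\deg_W\mathcal C .
\]
By (i), this contradicts our assumption on $\mathcal C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:interp}]
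Choose a positive integer $N_0$ such that all the $N_0/W_a$ and $N_0/V_a$ are integers. The monomials of weight at most $N_0$ embed $\bbA^d$ in a projective space. Let $\cX$ be the closure of the image. Let $\cI$ be the ideal sheaf on $\cX$ which is trivial away from the centres, and whose completion at each centre is generated by the $t_{kl}^{N_0/v_0}$ and the $u_i^{N_0/v_i}$. Let $\cX'$ be the blow-up of $\cX$ along $\cI$, with exceptional divisor $\mathcal E$, and let $\mathcal H$ be the pull-back of the hyperplane class.

The strict transform of a curve $\mathcal C\subset\bbA^d$ has intersection numbers $N_0\deg_W\mathcal C$ with $\mathcal H$ and $N_0h(\mathcal C)$ with $\mathcal E$. A curve lying over $\cX\setminus\bbA^d$ does not meet $\mathcal E$, and $-\mathcal E$ is positive on the curves which are contracted in $\cX$. So Lemma~\ref{lem:curve} shows that $\mathcal H-(1+1/(4d))\mathcal E$ is nef. For small rational $\epsilon>0$, the class $\mathcal H-\epsilon\mathcal E$ is ample. As $\mathcal H-\mathcal E$ is a combination of these two classes with positive coefficients, it is ample \cite[Corollary~1.4.10]{Lz}.

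For large $j$, we deduce from \cite[Lemma~5.4.24]{Lz} and Serre's vanishing theorem that
\[
H^1\left(\cX,\cI^j(j)\right)=H^1\left(\cX',\cO_{\cX'}(j\mathcal H-j\mathcal E)\right)=0 .
\]
So the sections of $\cO_{\cX}(j)$ map onto $\cO_{\cX}/\cI^j$. For large $j$, these sections come from forms of degree $j$ on the projective space, and so are polynomials of weight at most $N=jN_0$. At each centre, the elements of $\cI^j$ have order at least $N$. Hence the coefficients of order less than $N$ in \eqref{eq:entry} can be prescribed at all the centres at once, by a polynomial $P$ of weight at most $N$. That is, the rows are linearly independent.
\end{proof}

\section{Proof of Main Result}
\label{sect:proof}

We keep the counterexample of Subsection~\ref{subsect:degen} and the number $\theta$ of Subsection~\ref{subsect:det}. Choose $m\geq n$ so large that Proposition~\ref{prop:synth} applies and that condition~(i) of Proposition~\ref{prop:interp} holds. This is possible by \eqref{eq:Q}, and because $Q$ grows exponentially with $m$ while $K^{n+r}$ is a polynomial in $m$. The choice of $m$ does not depend on the solutions used. It determines $Q$, $w_0$ and $\Sigma$.

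We now choose the solutions $(p^{(i)},q^{(i)})\in U$ in turn, for $i=1,\ldots,m$. We require that
\begin{itemize}
\item $w_i>\theta^{-m}K^dw_{i-1}$;
\item $q^{(i)}$ is not in the span of any set of at most $n-1$ of the earlier $q^{(i')}$;
\item $p^{(i)}\cdot(x-x')\neq0$ whenever $x,x'\in\Sigma$ are distinct and $Y(x)=Y(x')$.
\end{itemize}
The first requirement excludes finitely many solutions. By Lemmas~\ref{lem:degen}(a) and \ref{lem:points}(a), the other two exclude finitely many proper subspaces of $U$, and hence finitely many solutions. So the choice can be made.

Conditions (ii), (iii) and (iv) of Proposition~\ref{prop:interp} now hold. So the rows of our matrix are linearly independent for arbitrarily large $N$. This contradicts Proposition~\ref{prop:synth}, and Theorem~\ref{thm:main} is proved. \qed

\section{How to use Theorem~\ref{thm:main}}
\label{sect:how}

To apply the theorem to given Baker periods, we need to find suitable $\alpha_1,\ldots,\alpha_s$. We describe two ways of doing so.

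\subsection{A basis of a number field}

\begin{cor}
\label{cor:field}
Let $K\subset\bbC$ be a number field with integral basis $\alpha_1,\ldots,\alpha_s$. Let $\xi_1,\ldots,\xi_n$ be sums of numbers $\beta\log a$, with $\beta\in K$ and $a\in K^\times$, which are linearly independent over $\bbQ$. For every $\varepsilon>0$, there is $c>0$ such that
\[
|p\cdot\alpha+q\cdot\xi|\geq c\,\|(p,q)\|^{1-s-n-\varepsilon}
\]
for all non-zero $(p,q)\in\bbZ^{s+n}$. The exponent is best possible if $K$ and the $\xi_k$ are real.
\end{cor}

\begin{proof}
Let $\alpha_1^*,\ldots,\alpha_s^*$ be the dual basis for the trace, and let $\iota$ run through the embeddings of $K$ in $\bbC$. The sum $\sum_h\alpha_h\iota(\alpha_h^*)$ is $1$ when $\iota$ is the inclusion, and $0$ otherwise. So
\[
\beta\log a=\sum_{h=1}^s\alpha_h\sum_\iota\iota(\alpha_h^*\beta)\log\iota(a),
\]
where we use the given determination of $\log a$ for the inclusion. The inner sums are symmetric, so the $\xi_k$ have the form \eqref{eq:xi}. By Baker's theorem \cite[Chapter~2]{Ba}, a non-zero linear form in logarithms of algebraic numbers with algebraic coefficients is transcendental. Hence the $s+n$ numbers are linearly independent, and Theorem~\ref{thm:main} applies.
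\end{proof}

\subsection{The span of the conjugates}

One can often take $s$ much smaller than the degree. Put $\mathcal W=\Qbar\oplus(\Qbar\otimes_{\bbZ}\Qbar^\times)$, with the Galois group of $\Qbar$ acting on every factor. To an expression $\xi=\beta_0+\sum_j\beta_j\log a_j$, we attach $\widehat\xi=(\beta_0,\sum_j\beta_j\otimes a_j)\in\mathcal W$.

\begin{cor}
\label{cor:rank}
Let $\xi_1,\ldots,\xi_n$ be Baker periods such that $1,\xi_1,\ldots,\xi_n$ are linearly independent over $\bbQ$. Let $s$ be the dimension of the $\Qbar$-span of the conjugates of $(1,\widehat\xi_1,\ldots,\widehat\xi_n)$ in $\Qbar\oplus\mathcal W^n$. For every $\varepsilon>0$, there is $c>0$ such that
\[
|q_0+q\cdot\xi|\geq c\,\|(q_0,q)\|^{1-s-n-\varepsilon}
\]
for all non-zero $(q_0,q)\in\bbZ^{n+1}$. In particular, $\mu(\xi_1)\leq s+1$ if $n=1$ and $\xi_1$ is real.
\end{cor}

\begin{proof}
By Galois descent, the span has a basis of invariant vectors. Let $\alpha_1,\ldots,\alpha_s$ be the coordinates of $(1,\widehat\xi_1,\ldots,\widehat\xi_n)$ in this basis, and let $A$ be their $\bbQ$-span. They are linearly independent over $\bbQ$, since otherwise all the conjugates would lie in a hyperplane. The first component shows that $1\in A$.

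An invariant element of $\Qbar\otimes\Qbar^\times$ is the average of its conjugates, so it is represented by a family of pairs which the Galois group permutes. Also, $\gamma\otimes a\mapsto\gamma\log a$ defines a $\Qbar$-linear map to $\bbC/\Qbar\pi$. Using \eqref{eq:pi}, we find that each $\xi_k$ lies in $A+\sum_h\alpha_h\cS$. So $A+\sum_k\bbQ\xi_k$ has a basis made up of the $\alpha_h$ and at most $n$ numbers of the form \eqref{eq:xi}. We apply Theorem~\ref{thm:main} to this basis, after clearing a fixed denominator.
\end{proof}

If $\xi_k=\log a_k$ for all $k$, then $s-1$ is the rank of the group generated by the tuples $(\sigma a_k/a_k)_{k}$. For $n=1$, we recover the theorem of \cite{C3}. For $n\geq2$, we obtain the counterpart of \cite{CC} for forms with a constant term.

\section{Examples}
\label{sect:eg}

\subsection{Example 1: integrals of rational functions}

\begin{thm}
\label{thm:eg1}
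For $1\leq k\leq n$, let
\[
\xi_k=\beta_k\pi+\int_0^1R_k(x)\,dx,
\]
where $\beta_k$ is a real algebraic number and $R_k\in\bbQ(x)$ has no pole in $[0,1]$. Suppose that $1,\xi_1,\ldots,\xi_n$ are linearly independent over $\bbQ$. For every $\varepsilon>0$, there is $c>0$ such that
\[
|q_0+q_1\xi_1+\cdots+q_n\xi_n|\geq c\,\|(q_0,q)\|^{-n-\varepsilon}
\]
for all non-zero $(q_0,q)\in\bbZ^{n+1}$. In particular, every irrational number of this form has irrationality exponent $2$.
\end{thm}

\begin{proof}
Let $R\in\bbQ(x)$ have finite poles $z_j\notin[0,1]$, with residues $\gamma_j$. Then $R-\sum_j\gamma_j/(x-z_j)$ lies in $\bbQ(x)$ and has no residues, so it has a primitive $S\in\bbQ(x)$. For suitable determinations of the logarithms,
\[
\int_0^1R(x)\,dx=S(1)-S(0)+\sum_j\gamma_j\log\left(1-1/z_j\right).
\]
The last sum is symmetric. By \eqref{eq:pi}, each $\xi_k$ is therefore a rational number plus an element of $\cS$. We absorb the rational numbers into $q_0$, clear a fixed denominator, and apply Theorem~\ref{thm:main} with $s=1$ and $\alpha_1=1$.
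\end{proof}

A change of variable extends this to convergent integrals whose limits are rational or infinite. The theorem also covers $\Gamma'(a/b)/\Gamma(a/b)-\Gamma'(1)$, for integers $0<a<b$, since this equals
\[
b\int_0^1\frac{x^{b-1}-x^{a-1}}{1-x^b}\,dx .
\]

\subsection{Example 2: algebraic coefficients of large degree}

\begin{thm}
\label{thm:eg2}
Let $a_1,\ldots,a_t$ be non-zero rational numbers and let $\beta,\beta_0,\ldots,\beta_t$ be algebraic numbers. If
\[
\xi=\beta\pi+\beta_0+\beta_1\log a_1+\cdots+\beta_t\log a_t
\]
is real and irrational, then
\[
\mu(\xi)\leq1+\dim_{\bbQ}\left(\bbQ+\bbQ\beta_0+\cdots+\bbQ\beta_t\right)\leq t+3 .
\]
\end{thm}

\begin{proof}
Let $\alpha_1,\ldots,\alpha_s$ be a basis of the space in the statement. By \eqref{eq:pi}, $\xi-\beta_0$ has the form \eqref{eq:xi}. We apply Theorem~\ref{thm:main} with $n=1$, or with $n=0$ if $\xi$ lies in that space. In both cases, $|q\xi-p|\gg\|(p,q)\|^{-s-\varepsilon}$.
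\end{proof}

Here are some special cases of the last two theorems.

\begin{center}
\begin{tabular}{|c|c|c|}\hline
$\xi$ & $s$ & result \\ \hline
$\int_0^1dx/(x^3+x+1)$ & $1$ & $\mu(\xi)=2$ \\ \hline
$2^{1/100}\,\pi$ & $1$ & $\mu(\xi)=2$ \\ \hline
$\log3+2^{1/100}\,\pi$ & $1$ & $\mu(\xi)=2$ \\ \hline
$2^{1/100}+\pi$ & $2$ & $\mu(\xi)\leq3$ \\ \hline
$2^{1/100}\log3$ & $2$ & $\mu(\xi)\leq3$ \\ \hline
\end{tabular}
\end{center}

All five numbers are transcendental, by Baker's theorem.

\begin{thebibliography}{99}

\bibitem{Ba}
A. Baker, \emph{Transcendental Number Theory}, Cambridge University Press, 1975.

\bibitem{BM}
D. Bertrand, D. W. Masser, \emph{Linear forms in elliptic integrals}, Invent. Math. {\bf 58} (1980), 283--288.

\bibitem{C1}
G. V. Chudnovsky, \emph{Irrationality exponents of logarithmic numbers: values, quotients, and graded approximation}, arXiv:2610.28079.

\bibitem{C2}
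G. V. Chudnovsky, \emph{Linear forms in logarithms of rational numbers: an ineffective measure with the best possible exponent}, arXiv:2611.30820.

\bibitem{C3}
G. V. Chudnovsky, \emph{Logarithms of algebraic numbers: the irrationality exponent and the rank of conjugate ratios}, arXiv:2611.35134.

\bibitem{CC}
G. V. Chudnovsky, D. V. Chudnovsky, \emph{Linear forms in logarithms of algebraic numbers and the rank of conjugate tuples}, arXiv:2611.39117.

\bibitem{Fa}
G. Faltings, \emph{Diophantine approximation on abelian varieties}, Ann. of Math. {\bf 133} (1991), 549--576.

\bibitem{Fu}
W. Fulton, \emph{Intersection Theory} (2nd ed.), Springer, Berlin, 1998.

\bibitem{Ha}
D. Hanson, \emph{On the product of the primes}, Canad. Math. Bull. {\bf 15} (1972), 33--37.

\bibitem{La}
M. Laurent, \emph{Linear forms in two logarithms and interpolation determinants}, Acta Arith. {\bf 66} (1994), 181--199.

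\bibitem{Lz}
R. Lazarsfeld, \emph{Positivity in Algebraic Geometry I}, Springer, Berlin, 2004.

\bibitem{LJZ}
J. Liu, K. Jiang, P. Zhang, \emph{Irrationality exponents of logarithms of positive rational numbers}, arXiv:2610.10192.

\bibitem{OAI}
OpenAI, \emph{The irrationality exponent of $\pi$ is $2$}, preprint, 24 September 2026, \texttt{github.com/openai/math}.

\bibitem{Ph}
P. Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France {\bf 114} (1986), 355--383.

\bibitem{Ro}
K. F. Roth, \emph{Rational approximations to algebraic numbers}, Mathematika {\bf 2} (1955), 1--20.

\bibitem{Sc}
W. M. Schmidt, \emph{Simultaneous approximation to algebraic numbers by rationals}, Acta Math. {\bf 125} (1970), 189--201.

\end{thebibliography}

\end{document}
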